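# The Hang–Wang–Yan conjecture and sharp extension inequalities on manifolds with boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a compact manifold with boundary, of dimension $n\ge3$, whose conformal class contains a scalar-flat metric. We prove that, unless $M$ is conformally a ball, some scalar-flat conformal metric encloses more volume than the Euclidean ball with the same boundary area. This was conjectured by Hang, Wang and Yan, and it implies that the maximal isoperimetric ratio is always attained. The proof identifies the global obstruction as a mass in dimension $n+1$. We also prove the analogous strict inequality proposed by Dou and Zhu for the Hardy–Littlewood–Sobolev extension operator.

## 1. Introduction

Throughout, $(M^n,g)$ is a smooth compact connected Riemannian manifold with nonempty boundary, and $n\ge3$. We write $\mathbb B$ for the closed unit ball, $\omega_n$ for its volume, $\mathbb H=\{x_n\ge0\}$, and $\delta$ for the Euclidean metric. Put
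$$c=\frac{n-2}{4(n-1)},\quad p=\frac{2(n-1)}{n-2},\quad q=\frac{2n}{n-2},\quad L_g=-\Delta_g+cR_g,\quad B_g=\partial_\nu+2cH_g .$$
Here $\nu$ is the outer normal and $H=n-1$ on $\partial\mathbb B$. Note that $pc=\frac12$ and $(n-1)q=np$. The conjugate exponents are $p'$ and $q'$.

The class $[g]$ contains a scalar-flat metric exactly when the first Dirichlet eigenvalue $\lambda_1(L_g)$ is positive. In that case Hang, Wang and Yan [HWY2] defined
$$\Theta(M,g)=\sup\left\{\frac{|M|_{\tilde g}}{|\partial M|_{\tilde g}^{\,n/(n-1)}}:\ \tilde g\in[g],\ R_{\tilde g}=0\right\}.$$
(They use its $n$-th root.) This is the $q$-th power of the norm of the Poisson extension $L^p(\partial M)\to L^q(M)$. They proved the following in [HWY1] and [HWY2, Theorem 1.1]:

- $\Theta(\mathbb B,\delta)$ equals the Euclidean isoperimetric constant $\Theta_n=\omega_n(n\omega_n)^{-n/(n-1)}$.
- Always $\Theta_n\le\Theta(M,g)<\infty$.
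- The supremum is attained if $\Theta(M,g)>\Theta_n$.

In analogy with the Aubin–Schoen theorem for the Yamabe problem, they conjectured that the inequality is strict unless $M$ is conformally a ball [HWY2, Conjecture 1.1].

**Previous results.** To my knowledge, the conjecture was known in the following cases.

- The boundary has a nonumbilic point, and $n\ge12$ (Jin–Xiong [JX]) or $9\le n\le11$ (Chen–Jin–Ruan [CJR]).
- The boundary is umbilic, the Weyl tensor is nonzero at some boundary point, and $n\ge10$ [JX] or $7\le n\le9$ [CJR].
- $M$ is a Euclidean annulus with a sufficiently small hole (Gluck–Zhu [GZ]).

We prove it in full.

**Theorem A.** *Suppose $\lambda_1(L_g)>0$. If $(M,g)$ is not conformally diffeomorphic to $\mathbb B$, then $\Theta(M,g)>\Theta_n$. Consequently, $\Theta(M,g)$ is attained by a smooth scalar-flat metric whenever $\lambda_1(L_g)>0$.*

Dou and Zhu [DZ, §1.2] recalled this conjecture and posed the parallel problem for their Hardy–Littlewood–Sobolev inequality. Suppose that the form
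$$\mathcal E_g(u,v)=\int_M\big(\langle\nabla u,\nabla v\rangle+cR_guv\big)+2c\int_{\partial M}H_guv$$
is positive definite on $H^1(M)$, so that $(L_g,B_g)$ has a positive Green function. Up to normalization, their constant is the conformal invariant
$$J(M,g)=\sup\left\{\|u\|_{L^q(M)}/\|B_gu\|_{L^{p'}(\partial M)}:\ L_gu=0,\ u\ne0\right\}.$$
By their sharp inequality with $\alpha=2$, the constant $J_n:=J(\mathbb B,\delta)$ is attained at $u=1$. They proposed, without proof, that $J>J_n$ for Euclidean domains other than balls when $n=3,4,5$.

**Theorem B.** *Let $M$ be orientable, of any dimension $n\ge3$, with $\mathcal E_g$ positive definite. If $(M,g)$ is not conformally diffeomorphic to $\mathbb B$, then $J(M,g)>J_n$.*

**Results used.** Besides standard elliptic theory and Riemannian geometry, we use the following.

1. *The positive mass theorem.* A smooth complete asymptotically flat manifold with finitely many ends and nonnegative integrable scalar curvature has nonnegative ADM mass at each end. This is classical in dimensions at most seven [SY1, Sc2] and for spin manifolds [Wi]. For all dimensions see [SY2, BW, KWW]. A nonorientable manifold is handled by passing to its orientation cover.
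2. *Its half-space version*, for Theorem B only. An oriented manifold asymptotic to $\mathbb H$ at a rate greater than $(n-2)/2$, with $R=0$ and $H=0$, has positive mass unless it is isometric to $\mathbb H$. Almaraz, Barbosa and de Lima [ABL] prove this whenever the usual positive mass theorem holds.
3. *The trace-free Korn inequality* [Da]. Let $(\mathcal DY)_{ij}=\partial_iY_j+\partial_jY_i-\frac2n(\operatorname{div}Y)\delta_{ij}$. On a bounded Lipschitz domain in $\mathbb R^n$, $n\ge3$, we have $\|Y\|_{H^1}\le C(\|\mathcal DY\|_2+\|Y\|_2)$.

Theorem A uses the positive mass theorem in dimension $n+1$, so its classical form suffices for $n\le6$. It is not used at all if $\partial M$ has a nonumbilic point.

**Method.** As in the work of Aubin [Au] and Schoen [Sc1], there is a local case and a global case.

In the local case we fix a gauge with the operator $\mathcal D$, an idea from Brendle [Br] and Brendle–Chen [BC]. On the flat ball, the gain then becomes the sum of squares (13).

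In the global case we find a scalar-flat conformal blow-up $\hat g$ with a harmonic function $t$ such that $t=0$ and $|\nabla t|=1$ on the boundary. The metric $\hat g+t^2d\theta^2$ is scalar-flat and has no cone angle, and its mass is the gain. Such warped products are a classical tool [FS, GL]. The normalization of the blow-up and its link with $\Theta$ are new.

## 2. Preliminaries

Fix a smooth cutoff $0\le\chi\le1$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Given a weight $\rho$, we write $F=\mathcal O(G)$ if $|\nabla^jF|\le C_jG\rho^{-j}$ for all $j\ge0$.

**Test functions.** Let $u\ge0$ be continuous on $M$, with $L_gu\le0$ weakly in the interior. Put $V=\int_Mu^q$ and $A=\int_{\partial M}u^p$. Then $V\le\Theta(M,g)A^{n/(n-1)}$. To see this, take $g$ scalar-flat and compare $u$ with the harmonic extensions of smooth functions slightly larger than $u|_{\partial M}$.

Let $V_\ell$ and $A_\ell$ be the volume and area of the Euclidean ball of radius $\ell$. If $\Theta(M,g)\le\Theta_n$ and $|A-A_\ell|\le A_\ell/2$, Taylor's formula gives
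$$D:=\frac{n-1}{\ell}(V-V_\ell)-(A-A_\ell)\le C_n\frac{(A-A_\ell)^2}{A_\ell}.\tag{1}$$
We prove Theorem A by violating (1).

**A first variation formula.** Let $\mathcal Rh=\partial_i\partial_jh_{ij}-\Delta\operatorname{tr}h$ be the linearized scalar curvature. Let $\operatorname{tr}'$ denote the trace tangential to the boundary. If $w=0$ and $\nabla w=-\nu$ on the boundary of $\Omega\subset\mathbb R^n$, two integrations by parts give
$$\int_\Omega w\,\mathcal Rh=\int_\Omega\langle\nabla^2w-(\Delta w)\delta,h\rangle-\int_{\partial\Omega}\operatorname{tr}'h,\qquad h\in C_c^\infty(\overline\Omega).\tag{2}$$

**A barrier.** For $0<a<n-1$ there is a smooth homogeneous function $\Gamma_a$ on $\mathbb H\setminus\{0\}$ with
$$\Gamma_a\simeq|y|^{-a},\qquad-\Delta\Gamma_a=|y|^{-a-2}.\tag{3}$$
Indeed, $a(a+2-n)$ is smaller than $n-1$, the first Dirichlet eigenvalue of the hemisphere. So the equation $(-\Delta_S-a(a+2-n))\phi=1$, with $\phi=1$ on the equator, has a positive solution. Take $\Gamma_a=|y|^{-a}\phi(y/|y|)$.

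**The order of flatness.** Fix any $o\in\partial M$. In a boundary chart taking $o$ to $0\in\mathbb H$, the conformal class has a unique representative $e^h$ with $h$ symmetric and trace-free. Let $k\in\{1,2,\dots,\infty\}$ be the supremum, over all such charts, of the order of vanishing of $h$ at $0$. At a nonumbilic point, $k=1$.

If $k<\infty$, fix an optimal chart and write $h=Q+O(|x|^{k+1})$, where $Q$ is a homogeneous polynomial of degree $k$.

**Lemma 1.** *There is $c_1>0$ such that, for every $\lambda>0$ and every smooth vector field $Y$ tangent to $\partial\mathbb H$,*
$$\int_{\mathbb H\cap\{\lambda<|x|<2\lambda\}}|Q-\mathcal DY|^2\ge c_1\lambda^{2k+n}.$$

*Proof.* By scaling, take $\lambda=1$. By Korn's inequality, $\mathcal D$ has closed range on the $H^1$ fields tangent to $\partial\mathbb H$. So if the claim fails, then $Q=\mathcal DY$ on the half-annulus for such a field $Y$.

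For $n\ge3$, third derivatives of $Y$ are constant linear combinations of second derivatives of $\mathcal DY$. Hence $Y$ is a polynomial, and we may replace it by its homogeneous part of degree $k+1$. The local diffeomorphism $x\mapsto x-Y(x)$ preserves $\mathbb H$. It pulls $e^h$ back to $(1-\frac2n\operatorname{div}Y)\delta+O(|x|^{k+1})$, which contradicts the maximality of $k$. ∎

## 3. Theorem A when $2k\le n-1$

### 3.1. Transfer to the ball

Let $P=-e_n$. For $z\in\mathbb B$ and small $\varepsilon>0$, put
$$d=|z-P|,\qquad\rho=|z-(1+\varepsilon)P|\simeq d+\varepsilon,\qquad s=\varepsilon/\rho\le1,\qquad w=\tfrac12(1-|z|^2)\le d.$$
The Möbius map $\Phi(z)=P+2(z-P)/d^2$ takes $\mathbb B\setminus\{P\}$ onto $\mathbb H$. It satisfies $|\Phi|\le2/d$, and its differential is $2d^{-2}\Omega(z)$ with $\Omega(z)$ orthogonal. For a small $\eta>0$, define
$$h_\varepsilon=\chi(\varepsilon|\Phi|)\,\Omega^Th(\eta\varepsilon\Phi)\,\Omega,\qquad Q_\varepsilon=\chi(\varepsilon|\Phi|)\,\Omega^TQ(\eta\varepsilon\Phi)\,\Omega .$$
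These tensors are smooth on $\mathbb B$, with $Q_\varepsilon=\mathcal O(\eta s^k)$ and $h_\varepsilon-Q_\varepsilon=\mathcal O(\eta s^{k+1})$. The region $\{\rho\ge3\varepsilon\}$ with the metric $e^{h_\varepsilon}$ embeds conformally in $M$, taking $\partial\mathbb B$ into $\partial M$.

Constants are independent of $\varepsilon$. They are also independent of $\eta$ until $\eta$ is fixed.

**Lemma 2.** *There is a smooth vector field $X=\mathcal O(\eta\rho s^{k-1/4})$, tangent to $\partial\mathbb B$, such that $T=Q_\varepsilon-\mathcal DX$ satisfies, for some function $b$,*
$$T=\mathcal O(\eta s^k),\qquad\operatorname{tr}T=0,\qquad\operatorname{div}T=0,\qquad Tz=bz\ \text{ on }\partial\mathbb B.\tag{4}$$

*Proof.* Use a dyadic partition of unity to write $Q_\varepsilon=\sum_rQ^r$, where $r=2^j\varepsilon\lesssim1$ and $Q^r$ is supported in $\{\rho\simeq r\}$. Let $X^r$ minimize $\|Q^r-\mathcal DX\|_2$ among tangent $H^1$ fields, and choose it orthogonal to the tangent fields in $\ker\mathcal D$. The Korn and Sobolev inequalities give existence and
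$$\|X^r\|_{L^q}+\|\nabla X^r\|_{L^2}\lesssim\eta(\varepsilon/r)^kr^{n/2}.$$

The Euler–Lagrange equation says that $Q^r-\mathcal DX^r$ satisfies the last two conditions in (4). By Korn's inequality this system is coercive, so the usual local estimates hold up to the boundary. Apply them around $z$ at scale $\ell=\max(\rho(z),r)$. There $Q^r$ vanishes unless $\ell\simeq r$, so
$$|\nabla^mX^r(z)|\le C_m\eta(\varepsilon/r)^k(r/\ell)^{n/2}\ell^{1-m}.$$
Let $X=\sum_rX^r$. Since $k<n/2$, summation gives $|\nabla^mX|\lesssim\eta s^k\rho^{1-m}$ whenever $k+m>1$. This proves (4), and also the bound on $X$ when $k\ge2$.

If $k=1$, summation gives $|X(P)|\lesssim\eta\varepsilon\log(1/\varepsilon)$. Subtract a rotation field of this size to make $X(P)=0$, which leaves $T$ unchanged. Now $\nabla X=\mathcal O(\eta s^{3/4})$, and integration from $P$ gives $|X|\lesssim\eta\rho s^{3/4}$. ∎

Let $\varphi_t$, $0\le t\le1$, be the flow of $-X$. It preserves $\mathbb B$ and changes $\rho$ by a factor at most $e^{C\eta}$. Gronwall's inequality at scale $\rho$ gives $\varphi_t-\mathrm{id}=\mathcal O(\eta\rho s^{k-1/4})$. For $G=e^{h_\varepsilon}$ we obtain
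$$\varphi_1^*G=G-\mathcal L_XG+\int_0^1(1-t)\varphi_t^*\mathcal L_X^2G\,dt=\delta+Q_\varepsilon-\mathcal L_X\delta+\mathcal O(\eta s^{k+1/2}),$$
because $2k-\frac12\ge k+\frac12$. The conformal metric of determinant one is therefore
$$\gamma=e^{T+E},\qquad\operatorname{tr}E=0,\qquad E=\mathcal O(\eta s^{k+1/2}).\tag{5}$$
For small $\eta$, the region $(\{\rho\ge4\varepsilon\},\gamma)$ embeds conformally in $M$.

Translate $\Gamma_a$ so that its pole is $(1+\varepsilon)P$. Now fix $\eta$ so small that $L_\gamma\Gamma_a\ge\frac12\rho^{-a-2}$ for $a=k$ and $a=k+\frac12$. Both values lie in $(0,n-1)$. Then $L_\gamma$ obeys the maximum principle, and its Dirichlet problem is uniquely solvable. Comparison and Schauder estimates give, for these $a$,
$$L_\gamma\psi=\mathcal O(s^a\rho^{-2}),\quad\psi|_{\partial\mathbb B}=\mathcal O(s^a)\quad\Longrightarrow\quad\psi=\mathcal O(s^a).\tag{6}$$

### 3.2. A lower bound for $T$

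The operator $\mathcal D$ is conformally covariant. Hence $|T|=|(\eta\varepsilon)^kQ-\mathcal D(\Phi_*X)|\circ\Phi$ where $\varepsilon|\Phi|\le1$. On $\{\lambda<|\Phi|<2\lambda\}$ with $\lambda\ge1$, we have $d\simeq\lambda^{-1}$ and $dz\simeq\lambda^{-2n}dx$. So Lemma 1 gives
$$\int_{\mathbb B}\frac{|T|^2}{d^j}\gtrsim\varepsilon^{2k}\sum_{\lambda\text{ dyadic},\ 1\le\lambda\le1/(2\varepsilon)}\lambda^{2k+j-n},\qquad j=1,2.\tag{7}$$

We also have
$$\int_{\mathbb B}\frac{|T|^2}{d}\lesssim\int_{\mathbb B}w|\nabla T|^2+\int_{\partial\mathbb B}b^2.\tag{8}$$
To prove this, take $Y=w\big((z-P)/d^2-z/d\big)$. Using $z\cdot(z-P)=d^2/2-w$ and $w\le d$, one finds $\operatorname{div}Y\ge1/d-n-2$ and $|Y|^2\le4w/d$. Integration by parts gives
$$\int|T|^2/d\lesssim\int w|\nabla T|^2+\int|T|^2.$$
The weighted Poincaré inequality on the ball bounds $\int|T-\overline T|^2$ by $C\int w|\nabla T|^2$, where $\overline T$ is the mean. Finally, (4) gives $\int_{\mathbb B}T_{ij}=\int_{\partial\mathbb B}b\,z_iz_j$, which controls $\overline T$ and proves (8). The trace of this identity shows that $\int_{\partial\mathbb B}b=0$.

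### 3.3. The test function

Solve $L_\gamma(1+\psi_1)=0$ and $L_\gamma\psi_2=0$ with boundary values
$$\psi_1=-\frac{b}{2(p-1)},\qquad\psi_2=s^{k+1/2}.$$
By (6), $\psi_1=\mathcal O(s^k)$ and $0\le\psi_2=\mathcal O(s^{k+1/2})$. The boundary values of $\psi_2$, its gradient bound, and Harnack's inequality at scale $\varepsilon$ show that $\psi_2\gtrsim1$ on $\{\rho\le5\varepsilon\}$. So for a constant $K$ independent of $\varepsilon$, the function
$$u=1+\psi,\qquad\psi=\psi_1-K\psi_2,$$
is negative on that set.

Transfer $u_+$ conformally to $M$ and extend it by zero. The result is a continuous weak subsolution, with
$$V=\int_{\mathbb B}u_+^q\,dz,\qquad A=\int_{\partial\mathbb B}u_+^p\,dA_\gamma .$$
In the rest of this section, $\equiv$ means equality up to $O(\varepsilon_1)$, where
$$\int_{\mathbb B}s^{2k+1/2}\rho^{-1}+\int_{\partial\mathbb B}s^{2k+1/2}\lesssim\varepsilon_1:=\varepsilon^{2k+1/2}+\varepsilon^{n-1}.$$

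*Volume.* A metric of determinant one has scalar curvature $-\partial_i\partial_j\gamma^{ij}+\gamma^{ij}\Gamma^m_{il}\Gamma^l_{jm}$, in terms of its Christoffel symbols. For $\gamma=e^S$ this equals
$$\partial_i\partial_jS_{ij}-\partial_i(S_{il}\partial_jS_{jl})+\tfrac12|\operatorname{div}S|^2-\tfrac14|\nabla S|^2+O(|S|^2|\nabla^2S|+|S||\nabla S|^2).$$
So (4) and (5) give
$$R_\gamma=\partial_i\partial_jE_{ij}-\tfrac14|\nabla T|^2+O(s^{2k+1/2}\rho^{-2}).\tag{9}$$
In particular, $\int wR_\gamma\psi\equiv0$. Put $\beta=E(z,z)$ on $\partial\mathbb B$. By (2), $\int w\,\partial_i\partial_jE_{ij}=\int_{\partial\mathbb B}\beta$.

The equation for $u$ reads
$$-\Delta\psi=\partial_i\big((\gamma^{ij}-\delta_{ij})\partial_j\psi\big)-cR_\gamma(1+\psi).$$
Multiply by $w$ and integrate. The left side becomes $n\int_{\mathbb B}\psi-\int_{\partial\mathbb B}\psi$. By (4), the first term on the right is $\equiv-\int_{\mathbb B}z_iT_{ij}\partial_j\psi=-\int_{\partial\mathbb B}b\psi$. Therefore
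$$n\int_{\mathbb B}\psi\equiv\int_{\partial\mathbb B}(\psi-b\psi-c\beta)+\frac c4\int_{\mathbb B}w|\nabla T|^2.\tag{10}$$
This identity uses only $L_\gamma(1+\psi)=0$ and $\psi=\mathcal O(s^k)$. By convexity, $u_+^q\ge1+q\psi$, and hence
$$(n-1)(V-\omega_n)\ge\int_{\partial\mathbb B}\Big(p\psi-pb\psi-\frac\beta2\Big)+\frac18\int_{\mathbb B}w|\nabla T|^2-C\varepsilon_1.\tag{11}$$

*Area.* The area element is
$$dA_\gamma=\gamma^{-1}(z,z)^{1/2}dA=\Big(1-\frac{b+\beta}2+\frac{b^2}8+O(s^{2k+1/2})\Big)dA.$$
Since $\int b=0$, it follows that
$$A-n\omega_n\equiv\int_{\partial\mathbb B}\Big(p\psi-\frac\beta2+\frac{p(p-1)}2\psi^2-\frac p2b\psi+\frac{b^2}8\Big).\tag{12}$$
On the boundary, $\psi=-b/(2(p-1))+O(s^{k+1/2})$. Using $\int b=0$ again, we get $A-n\omega_n=O(\varepsilon^{k+1/2})$. So the right side of (1), with $\ell=1$, is $O(\varepsilon^{2k+1})$.

*The gain.* Subtract (12) from (11). The linear terms cancel. At $\psi=-b/(2(p-1))$, the remaining boundary integrand is
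$$-\frac p2b\psi-\frac{p(p-1)}2\psi^2-\frac{b^2}8=\frac{b^2}{8(p-1)}.$$
Thus
$$D\ge\frac18\int_{\mathbb B}w|\nabla T|^2+\frac{n-2}{8n}\int_{\partial\mathbb B}b^2-C\varepsilon_1.\tag{13}$$
By (7) and (8), the two positive terms sum to at least a constant times $\varepsilon^{2k}$ if $2k<n-1$, and to at least a constant times $\varepsilon^{n-1}\log(1/\varepsilon)$ if $2k=n-1$. In either case they dominate $\varepsilon_1$. So (1) fails for small $\varepsilon$, and $\Theta(M,g)>\Theta_n$.

## 4. A mass in one more dimension

Let $\hat M=M\setminus\{o\}$. Suppose that $k\ge\tau>0$, and choose a chart in which $h=O(|x|^\tau)$. In the inverted coordinates $y=x/|x|^2$, the conformal class on $\hat M$ contains a metric $g_0=\delta+\mathcal O(\rho^{-\tau})$. On $\hat M$, the weight $\rho\ge1$ is a smooth function equal to $|y|$ near infinity.

By the hypothesis $\lambda_1(L_g)>0$, the Sobolev inequality and conformal invariance,
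$$\|\phi\|_q^2\le C\int_{\hat M}\phi L_{g_0}\phi\tag{14}$$
for compactly supported $\phi$ vanishing on the boundary. In particular, the maximum principle holds on bounded subdomains.

**Lemma 3.** *Let $0<a<n-1$, and let $g_0$ be any conformal metric of the form $\delta+\mathcal O(\rho^{-\tau})$ in half-space coordinates at infinity.*

1. *If $F=\mathcal O(\rho^{-a-2})$ and $f=\mathcal O(\rho^{-a})$, then the problem $L_{g_0}\psi=F$, $\psi|_{\partial\hat M}=f$ has a solution $\psi=\mathcal O(\rho^{-a})$.*
2. *If $L_{g_0}\psi\ge0$, $\psi|_{\partial\hat M}\ge0$ and $\psi\ge-C\rho^{-a}$, then $\psi\ge0$.*

*Proof.* Extend $\Gamma_a$ from the end to a positive smooth function on $\hat M$. Then $L_{g_0}\Gamma_a+F_0\ge\frac12\rho^{-a-2}$ for some smooth compactly supported $F_0\ge0$.

Solve $L_{g_0}v_j=F_0$ with zero boundary values on an exhaustion by bounded domains. The $v_j$ are nonnegative, and they are locally uniformly bounded by (14). Comparison in the end gives $v_j\le C\Gamma_a$. Adding a limit of the $v_j$ to $\Gamma_a$, we obtain $\tilde\Gamma_a\simeq\rho^{-a}$ with $L_{g_0}\tilde\Gamma_a\ge\frac12\rho^{-a-2}$ everywhere.

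Part 1 follows by exhaustion, comparison with $\tilde\Gamma_a$, and Schauder estimates. For part 2, apply the maximum principle to $\psi+\lambda\tilde\Gamma_{a/2}$ and let $\lambda\downarrow0$. ∎

In the rest of Sections 4 and 5 we assume $2k\ge n$ and take $\tau=n/2$.

### 4.1. The normalized blow-up

Lemma 3 with $a=\tau-1$ gives a solution $G=y_n+\mathcal O(\rho^{1-\tau})$ of $L_{g_0}G=0$ that vanishes on $\partial\hat M$. It is positive in the interior. By Hopf's lemma, $|\nabla G|>0$ on the boundary.

Lemma 3 with $a=\tau$ then gives a positive function $v=1+\mathcal O(\rho^{-\tau})$ with
$$L_{g_0}v=0,\qquad v=|\nabla G|_{g_0}^{(n-2)/n}\ \text{ on }\partial\hat M.$$
Put $\hat g=v^{4/(n-2)}g_0$ and $t=G/v$. Then
$$R_{\hat g}=0,\qquad\Delta_{\hat g}t=0,\qquad t=0\ \text{ and }\ |\nabla t|_{\hat g}=1\ \text{ on }\partial\hat M.\tag{15}$$

Since $t=y_n+\mathcal O(\rho^{1-\tau})$, we may replace the coordinate $y_n$ by $t$ near infinity. In the new coordinates write $\hat g=\delta+h$, where now $h=\mathcal O(\rho^{-\tau})$. Extend $h$ smoothly to all of $\mathbb H$.

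Let $\Sigma_\Lambda$ be $\partial\hat M$ with the part $\{|y|>\Lambda\}$ of the end removed. It includes every compact boundary component. Define
$$\alpha=\lim_{\Lambda\to\infty}\Big(|\Sigma_\Lambda|_{\hat g}-\int_{\partial\mathbb H\cap\{|y|<\Lambda\}}(1+\tfrac12\operatorname{tr}'h)\Big),\qquad\mathfrak m=\int_{\mathbb H}y_n\mathcal Rh-2\alpha.$$
The limit exists because $|h|^2=O(\rho^{-n})$. The last integral converges absolutely, because $R_{\hat g}=0$ implies $\mathcal Rh=O(\rho^{-n-2})$.

**Proposition 4.** *We have $\mathfrak m\ge0$. If $\mathfrak m=0$, then $(M,g)$ is conformally diffeomorphic to $\mathbb B$.*

### 4.2. Applying the positive mass theorem

We need the Hardy inequality
$$\int_{\hat M}\zeta^2/\rho\le C\int_{\hat M}t|\nabla\zeta|^2\tag{16}$$
for compactly supported $\zeta$, with no boundary condition.

On the end, use the field $Y=y_n(y/|y|^2+e_n/|y|)$. It satisfies $\operatorname{div}Y\ge1/|y|$ and $|Y|^2\le4y_n/|y|$. Since $Y\cdot y\ge0$, the term on the inner hemisphere has the favourable sign when we integrate by parts. This bounds the integral over the end.

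On the compact part, $t$ is comparable to the distance to the boundary. Use the Poincaré inequality on a connected interior subdomain meeting the end. In a collar, use the elementary inequality $\int_0^1\zeta^2\lesssim\int_0^2r\zeta'^2+\int_1^2\zeta^2$. This proves (16).

Let $N^{n+1}$ be $\hat M\times S^1$ with the circles over $\partial\hat M$ collapsed, where $S^1=\mathbb R/2\pi\mathbb Z$. For a metric $\gamma$ on $\hat M$, put
$$\bar\gamma=\gamma+t^2d\theta^2,\qquad\sigma_\gamma=tR_\gamma-2\Delta_\gamma t.$$
Away from the axis $\{t=0\}$, the metric $\bar\gamma$ has scalar curvature $\sigma_\gamma/t$ and volume element $t\,dv_\gamma\,d\theta$.

**Lemma 5.** *There are $c_0,C>0$ with the following property. Let $\gamma$ be a smooth metric with $\frac12\hat g\le\gamma\le2\hat g$, equal to $\delta$ near infinity. Assume $|\nabla t|_\gamma=1$ on $\partial\hat M$ and $\rho|\sigma_\gamma|\le c_0$. Then*
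$$\int\sigma_\gamma\,dv_\gamma\le C\int\rho\,\sigma_\gamma^2\,dv_\gamma.$$

*Proof.* Write $\sigma=\sigma_\gamma$, and suppose that $I:=\int(\sigma-c_0^{-1}\rho\sigma^2)\,dv_\gamma>0$. For compactly supported $\zeta$ on $N$, set
$$\mathcal Y(\zeta)=\int_N\Big(\frac{4n}{n-1}|\nabla\zeta|^2+R_{\bar\gamma}(1+\zeta)^2\Big).$$
We have $\sigma(1+\zeta)^2\ge\sigma-c_0^{-1}\rho\sigma^2-2c_0\zeta^2/\rho$. Applying (16) for each $\theta$, with $c_0$ small, gives
$$\mathcal Y(\zeta)\ge2\pi I+\int_N|\nabla\zeta|^2.\tag{17}$$

Next we smooth $\bar\gamma$ along the axis. In Fermi coordinates, $\gamma=dr^2+\gamma_r$ and $t=r+O(r^2)$. Use $\xi=re^{i\theta}$ as the normal coordinate on $N$. The metric $\gamma_*=|d\xi|^2+\gamma_0$ is smooth, and
$$\bar\gamma-\gamma_*=(\gamma_r-\gamma_0)+(t^2/r^2-1)(r\,d\theta)^2.$$
This difference vanishes near infinity, and its derivatives of order $j\le2$ are $O(r^{1-j})$. Hence
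$$\bar\gamma_\varepsilon=\bar\gamma-\chi(r/\varepsilon)(\bar\gamma-\gamma_*)$$
is smooth. It differs from $\bar\gamma$ by $O(\varepsilon)$, and only on a set $\mathcal T_\varepsilon=\mathcal K\cap\{r<2\varepsilon\}$ with $\mathcal K$ compact. On this set both scalar curvatures are $O(1/r)$, uniformly in $\varepsilon$.

The Sobolev embedding on the two-dimensional normal discs bounds $\int r^{-3/2}\phi^2$ locally by $C\|\phi\|_{H^1}^2$. Together with the Sobolev inequality on $N$, this gives
$$\int_{\mathcal T_\varepsilon}r^{-1}(1+\zeta)^2\le C_\gamma\,\varepsilon^{1/2}\Big(1+\int_N|\nabla\zeta|^2\Big).$$
So for small $\varepsilon$, the functional $\mathcal Y_\varepsilon$ of $\bar\gamma_\varepsilon$ satisfies (17) with the right side halved. Scaling $\zeta$ shows that its quadratic part is coercive. It therefore has a unique minimizer $\zeta\in\dot H^1(N)$.

The function $\phi=1+\zeta$ is nonnegative, because $|\phi|$ has the same energy. By the strong maximum principle it is positive. Its Euler–Lagrange equation says that $\phi^{4/(n-1)}\bar\gamma_\varepsilon$ is scalar-flat.

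Near infinity $N$ is Euclidean and $\phi$ is harmonic, so $\phi=1+a_0|x|^{1-n}+O(|x|^{-n})$ for $x\in\mathbb R^{n+1}$. Integration by parts gives
$$0<\pi I\le\mathcal Y_\varepsilon(\zeta)=-4n|S^n|\,a_0.$$
Thus $\phi^{4/(n-1)}\bar\gamma_\varepsilon$ is smooth, complete, scalar-flat and asymptotically flat, with ADM mass $2a_0<0$. This contradicts the positive mass theorem. ∎

### 4.3. Proof of Proposition 4

Let $\chi_\Lambda=\chi(|y|/\Lambda)$. Define $\gamma_\Lambda$ to be $\hat g$ on the compact part, and by
$$\gamma_\Lambda^{-1}=\delta+\chi_\Lambda(\hat g^{-1}-\delta)$$
on the end. Because $t=y_n$ there, the condition $|\nabla t|=1$ on the boundary is preserved. Also $\gamma_\Lambda=\delta+\chi_\Lambda h+\mathcal O(\rho^{-n})$.

As $\Lambda\to\infty$, formula (2) with $w=y_n$ gives
$$\int tR_{\gamma_\Lambda}dv=\int_{|y|>\Lambda}y_n\mathcal R(\chi_\Lambda h)+o(1)=-\int_{\partial\mathbb H}\chi_\Lambda\operatorname{tr}'h-\int_{\mathbb H}y_n\mathcal Rh+o(1).$$
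The divergence theorem gives
$$-2\int\Delta_{\gamma_\Lambda}t\,dv=2\big(|\Sigma_{2\Lambda}|_{\gamma_\Lambda}-\omega_{n-1}(2\Lambda)^{n-1}\big)=2\alpha+\int_{\partial\mathbb H}\chi_\Lambda\operatorname{tr}'h+o(1).$$
Adding these, we find $\int\sigma_{\gamma_\Lambda}dv\to-\mathfrak m$.

Following the variational idea of [SY1], take a symmetric tensor $\kappa$ compactly supported in the interior, and let $\gamma=\gamma_\Lambda+\lambda\kappa$. Then $\sigma_\gamma$ is $O(|\lambda|)$ on $\operatorname{supp}\kappa$, is $O(\Lambda^{-\tau-1})$ on $\{\Lambda\le|y|\le2\Lambda\}$, and vanishes elsewhere. So Lemma 5 applies for small $\lambda$ and large $\Lambda$, and $\int\rho\sigma_\gamma^2\lesssim\lambda^2+\Lambda^{-1}$.

The perturbation does not change $\int\Delta_\gamma t\,dv_\gamma$. Use the first variation of scalar curvature together with (15), and let $\Lambda\to\infty$. We get
$$-\mathfrak m+\lambda\int\langle\nabla^2t-t\operatorname{Ric}_{\hat g},\kappa\rangle\le C\lambda^2.$$
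Taking $\lambda=0$ gives $\mathfrak m\ge0$.

Suppose $\mathfrak m=0$. Then $\nabla^2t=t\operatorname{Ric}_{\hat g}$, so $\bar g=\hat g+t^2d\theta^2$ is Ricci-flat off the axis. Moreover $\nabla^2t=0$ on $\partial\hat M$. Thus the boundary is totally geodesic, and $t=r+O(r^3)$ in Fermi coordinates. It follows that $\bar g$ is $C^{2,1}$ across the axis.

The metric $\bar g$ is complete and Ricci-flat, hence smooth in harmonic coordinates. Its asymptotic volume ratio is one. By the Bishop–Gromov theorem, $(N,\bar g)$ is Euclidean space. The circle acts isometrically, with fixed set of codimension two and freely elsewhere, so it acts by standard rotations. The quotient $(\hat M,\hat g)$ is therefore isometric to $\mathbb H$.

It remains to fill in $o$. By continuity, the Weyl and Cotton tensors of $g$ vanish on $M$, and $\partial M$ is umbilic. By the Weyl–Schouten theorem, and since umbilic Euclidean hypersurfaces are spherical or flat, a neighbourhood of $o$ has a smooth conformal chart onto a half-ball. In this chart the conformal diffeomorphism $\hat M\to\mathbb B\setminus\{P\}$ is a Möbius map, by Liouville's theorem. So it extends to a conformal diffeomorphism $M\to\mathbb B$. ∎

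## 5. Theorem A when $2k\ge n$

By Proposition 4 we may assume $\mathfrak m>0$. Extend $y_1,\dots,y_{n-1}$ smoothly to $\hat M$, and set $y_n=t$ everywhere. On both $\hat M$ and $\mathbb H$, define
$$U=|e_n+\varepsilon y|^{2-n},\qquad W=y_n|e_n+\varepsilon y|^{-n}.$$
On $\mathbb H$ we have $\Delta U=0$ and $-\Delta W=2n\varepsilon U^{q-1}$. The second identity is also used in [JX].

The metric $U^{4/(n-2)}\delta$ on $\mathbb H$ is that of a Euclidean ball of radius $\ell=1/(2\varepsilon)$, with one boundary point removed. On this ball, $W/U$ is the function $(\ell^2-|x|^2)/(2\ell)$.

Let $\Delta'_h$ be the first variation of the Laplacian. The first variation of the scalar curvature of $U^{4/(n-2)}(\delta+\lambda h)$ is $U^{1-q}(U\mathcal Rh-2p\Delta'_hU)$. So (2), applied on the ball, becomes
$$(n-1)\varepsilon\int_{\mathbb H}U^q\operatorname{tr}h+p\int_{\mathbb H}W\Delta'_hU=\frac12\int_{\mathbb H}UW\,\mathcal Rh+\frac12\int_{\partial\mathbb H}U^p\operatorname{tr}'h.\tag{18}$$
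This holds first for compactly supported tensors, and then for our $h$ by cutoff and dominated convergence.

On $\hat M$, the chain rule gives $\Delta_{\hat g}U=\langle dy_i,dy_j\rangle U_{ij}+U_i\Delta_{\hat g}y_i$, and similarly for $W$. The term with $i=n$ in the second sum vanishes, because $t$ is harmonic. Therefore
$$|\Delta_{\hat g}U|\lesssim\varepsilon^2\rho^{-\tau}(1+\varepsilon\rho)^{-n},\qquad|\Delta_{\hat g}W+2n\varepsilon U^{q-1}|\lesssim\varepsilon\rho^{-\tau}(1+\varepsilon\rho)^{-n-1}.$$
Since $\tau=n/2$, these two functions have $L^{q'}$ norms $O(\varepsilon)$ and $O(1)$ respectively.

Use Lemma 3 with $a=n-\frac32$ to solve $-\Delta_{\hat g}\psi=\Delta_{\hat g}U$ with $\psi=0$ on $\partial\hat M$. By (14), $\|\psi\|_q=O(\varepsilon)$. The function $u=U+\psi$ is harmonic and nonnegative, and $u\sim(\varepsilon|y|)^{2-n}$ at infinity.

The factor relating $\hat g$ to $g$ is asymptotic to a multiple of $|y|^{n-2}$. So $u$ corresponds to a continuous solution of $L_gu=0$ on $M$, and it is an admissible test function. Let $V$ and $A$ be its volume and area.

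Green's formula and the norm bounds above give
$$2n\varepsilon\int U^{q-1}\psi\,dv_{\hat g}=-\int\psi\,\Delta_{\hat g}W\,dv_{\hat g}+O(\varepsilon)=\int W\Delta_{\hat g}U\,dv_{\hat g}+O(\varepsilon).$$
Since $u^q\ge U^q+qU^{q-1}\psi$, we obtain
$$\frac{n-1}\ell V\ge2(n-1)\varepsilon\int U^q\,dv_{\hat g}+p\int W\Delta_{\hat g}U\,dv_{\hat g}-C\varepsilon.$$

Now linearize the right side in $h$. Fixed compact parts of $\hat M$ or $\mathbb H$ contribute $O(\varepsilon)$. The quadratic remainders are bounded by
$$C\varepsilon\int\rho^{-n}(1+\varepsilon\rho)^{1-2n}=O(\varepsilon\log(1/\varepsilon)).$$
The linear terms are exactly the left side of (18). Hence
$$\frac{n-1}\ell(V-V_\ell)\ge\frac12\int_{\mathbb H}UW\,\mathcal Rh+\frac12\int_{\partial\mathbb H}U^p\operatorname{tr}'h+o(1).$$
For the area, $U\le1$ and $U\to1$ pointwise. The definition of $\alpha$ and dominated convergence give
$$A-A_\ell=\frac12\int_{\partial\mathbb H}U^p\operatorname{tr}'h+\alpha+o(1).$$
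Since $0\le UW\le y_n$ and $UW\to y_n$, subtraction yields
$$\liminf_{\varepsilon\to0}D\ge\frac12\int_{\mathbb H}y_n\mathcal Rh-\alpha=\frac{\mathfrak m}2>0.$$

On the other hand, $A-A_\ell=O(\varepsilon^{1-n/2})$ and $A_\ell\simeq\varepsilon^{1-n}$, so the right side of (1) is $O(\varepsilon)$. Thus (1) fails, and $\Theta(M,g)>\Theta_n$.

Together with Section 3, this proves the strict inequality in Theorem A. Attainment follows from [HWY2, Theorem 1.1] when $M$ is not conformally a ball, and from [HWY1] when it is. ∎

## 6. Proof of Theorem B

Put $\mu=(n-2)/2=2c(n-1)$. Then $1/p'=1-2c$ and $J_n=\omega_n^{1/q}\mu^{-1}(n\omega_n)^{-1/p'}$.

### 6.1. The case $2k\le n-2$

Here $n\ge4$ and $k+\frac12<n-2$. We use the notation of Section 3 and the metric $\gamma$ from (5).

For $0<a<n-2$ and small $\vartheta>0$, the function $\Gamma=\rho^{-a}-\vartheta w\rho^{-a-1}$ satisfies
$$-\Delta\Gamma\gtrsim\rho^{-a-2},\qquad(\partial_\nu+\mu)\Gamma\ge(\mu-a/2)\rho^{-a}+\vartheta\rho^{-a-1}.$$
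For small $\eta$ it is therefore a barrier for $(L_\gamma,B_\gamma)$. So the maximum principle holds for this boundary problem, and (6) holds with the boundary hypothesis $B_\gamma\psi=\mathcal O(s^a\rho^{-1})$.

Solve $L_\gamma(1+\psi_1)=L_\gamma\psi_2=0$ with
$$B_\gamma(1+\psi_1)=\mu,\qquad B_\gamma\psi_2=\varepsilon^{-1}\chi(\rho/5\varepsilon).$$
Then $\psi_1=\mathcal O(s^k)$ and $0\le\psi_2=\mathcal O(s^{k+1/2})$.

At boundary points with $\rho\le5\varepsilon$ we have $\psi_2\gtrsim1$. Otherwise $\partial_\nu\psi_2\ge1/(2\varepsilon)$ there, and the bound $|\nabla^2\psi_2|\lesssim\varepsilon^{-2}$ would make $\psi_2$ negative nearby. As in Section 3.3, the function $u=1+\psi$ with $\psi=\psi_1-K\psi_2$ is negative on $\{\rho\le5\varepsilon\}$ for a fixed large $K$.

By Kato's inequality, $u_+$ transfers to a weak subsolution on $M$ with boundary datum $\mu\mathbf 1_{\{u>0\}}$. Since $\mathcal E_g$ is positive definite, it lies below the solution with this datum. Hence
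$$J(M,g)\ge\frac{\|u_+\|_q}{\mu\,|\partial\mathbb B|_\gamma^{1/p'}}.$$
Put $A_*=|\partial\mathbb B|_\gamma-n\omega_n$. By Jensen's inequality in the numerator and concavity in the denominator, it suffices to prove
$$n\int_{\mathbb B}\psi>(1-2c)A_*.\tag{19}$$

Now let $\equiv$ mean equality up to $O(\varepsilon_2)$, where $\varepsilon_2=\varepsilon^{2k+1/2}+\varepsilon^{n-2}$. This bounds both $\int_{\mathbb B}s^{2k+1/2}\rho^{-2}$ and $\int_{\partial\mathbb B}s^{2k+1/2}\rho^{-1}$. As before, $A_*\equiv\int_{\partial\mathbb B}(-\beta/2+b^2/8)$.

With $\nu=z/|z|$, the mean curvature $H_\gamma$ is the Euclidean divergence of $\gamma^{-1}\nu/\gamma^{-1}(\nu,\nu)^{1/2}$. Conditions (4) give $\partial_\nu T(\nu,\nu)=-nb$ on the boundary. For the metric $e^T$ we therefore have
$$H_{e^T}\,dA_{e^T}=e^{-b}\big(n-1+\tfrac n2b\big)dA.$$
The part of $H_\gamma\,dA_\gamma$ linear in $E$ has integral $-\frac12\int_{\partial\mathbb B}\big((\operatorname{div}E)(\nu)+(n-2)\beta\big)$.

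Insert these formulas and (9) into the identity
$$\int_{\partial\mathbb B}B_\gamma u\,dA_\gamma=c\int_{\mathbb B}R_\gamma u+2c\int_{\partial\mathbb B}H_\gamma u\,dA_\gamma.$$
The terms with $\operatorname{div}E$ cancel. After division by $\mu$ we get
$$A_*\equiv\int_{\partial\mathbb B}\Big(\psi-2cb\psi+\big(2c-\tfrac12\big)b^2-2c\beta\Big)-\frac c{4\mu}\int_{\mathbb B}|\nabla T|^2.$$
Combining this with (10) yields
$$n\int_{\mathbb B}\psi-(1-2c)A_*\equiv\frac c4\int_{\mathbb B}\Big(w+\frac1\mu\Big)|\nabla T|^2+\Big(\frac12-\frac{7c}4\Big)\int_{\partial\mathbb B}b^2-(1-2c)\int_{\partial\mathbb B}b\psi.\tag{20}$$

The equations for $u$ give $\Delta\psi=O(s^{k+1/2}\rho^{-2})$ and $(\partial_\nu+\mu)\psi=-cb+O(s^{k+1/2}\rho^{-1})$. Testing with $\psi$, we find
$$-c\int_{\partial\mathbb B}b\psi\equiv\int_{\mathbb B}|\nabla\psi|^2+\mu\int_{\partial\mathbb B}\psi^2\ge0.$$
Since $c<\frac14$, the right side of (20) is at least a positive multiple of $\int|\nabla T|^2+\int b^2$, up to $O(\varepsilon_2)$. By the ordinary Hardy inequality and (8), this quantity controls $\int|T|^2/d^2$. By (7) with $j=2$, that integral dominates $\varepsilon_2$. This proves (19).

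### 6.2. The case $2k\ge n-1$

Use the setting at the start of Section 4, with $\tau=\frac n2-\frac34\in(\frac{n-2}2,n-2)$. The proof of Lemma 3 applies to the boundary condition $B_{g_0}\psi=\mathcal O(\rho^{-a-1})$ for $0<a<n-2$. One uses the barrier $|y|^{-a}-\vartheta y_n|y|^{-a-1}$ and the positivity of $\mathcal E_g$.

We obtain a conformal metric $\hat g=\delta+h$ on $\hat M$ with $h=\mathcal O(\rho^{-\tau})$, $R=0$ and $H=0$. Extend $h$ smoothly to $\mathbb H$. Let $\mathcal Hh=\sum_{a<n}(\partial_ah_{an}-\frac12\partial_nh_{aa})$ be the linearized mean curvature. By the divergence theorem, the mass of [ABL] is
$$m=\int_{\mathbb H}\mathcal Rh+2\int_{\partial\mathbb H}\mathcal Hh.$$
Both integrals converge absolutely. By [ABL] and the last paragraph of Section 4.3, $m>0$.

Extend $y$ to a smooth map $\hat M\to\mathbb H$. With $U$ and $W$ given by the formulas of Section 5, put
$$Z=U+(n-2)\varepsilon W,\qquad f=(n-2)\varepsilon U^{p-1},\qquad F=2n(n-2)\varepsilon^2U^{q-1}.$$
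On $\mathbb H$ we have $\Delta U=0$, $\partial_\nu U=f$, $-\Delta Z=F$ and $\partial_\nu Z=0$. For a metric $\gamma$ on $\hat M$ or $\mathbb H$, define
$$\mathcal G(\gamma)=\int FU+\int_\partial fZ-\int\langle\nabla U,\nabla Z\rangle-J_n\|F\|_{q'}\|f\|_{p'},$$
with all integrals and norms taken with respect to $\gamma$. Then $\mathcal G(\delta)=0$. We claim that
$$\mathcal G'(\delta)h=c\int_{\mathbb H}UZ\,\mathcal Rh+2c\int_{\partial\mathbb H}UZ\,\mathcal Hh.\tag{21}$$

Equivalently, the functional is stationary once its Dirichlet integral is replaced by $\mathcal E_\gamma(U,Z)$. That version is conformally invariant. So for compactly supported $h$ we may check it on $\mathbb B$, where $U=1$, $Z=1+\mu w$, $f=\mu$ and $F=n\mu$.

Let $V'$ and $A'$ be the variations of volume and area. The standard variation formula gives $(\int R+2\int_\partial H)'=4\mu A'$, and (2) gives $(\int wR)'=2(n-1)V'-2A'$. The first variation is thus
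$$\mu\Big(\frac nqV'+\frac1pA'\Big)-c\mu\big(2(n-1)V'+2A'\big)=0.$$
A cutoff extends (21) to our $h$.

Since $UZ\to1$ boundedly, (21) tends to $cm$ as $\varepsilon\to0$. In the difference $\mathcal G(\hat g)-\mathcal G'(\delta)h$, compact sets contribute $O(\varepsilon)$ and quadratic terms contribute $O(\varepsilon^{2\tau+2-n})=O(\varepsilon^{1/2})$. Hence $\mathcal G(\hat g)\to cm$.

Let $u$ and $v$ be the finite-energy solutions on $(\hat M,\hat g)$ of
$$\Delta u=0,\quad\partial_\nu u=f,\qquad\text{and}\qquad-\Delta v=F,\quad\partial_\nu v=0.$$
The functions $U$ and $Z$ solve these problems up to errors $O(\varepsilon\rho^{-\tau-1}(1+\varepsilon\rho)^{1-n})$ in the interior and $O(\varepsilon\rho^{-\tau}(1+\varepsilon\rho)^{1-n})$ on the boundary. These errors are $O(\varepsilon^{1/4})$ in $L^{q'}$ and $L^{p'}$ respectively.

By the Sobolev and trace inequalities, $u-U$ and $v-Z$ have energy norm $O(\varepsilon^{1/4})$. Therefore
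$$\int Fu-J_n\|F\|_{q'}\|f\|_{p'}=\mathcal G(\hat g)+\mathcal E_{\hat g}(u-U,v-Z)\longrightarrow cm>0.$$
Hölder's inequality now gives $\|u\|_q>J_n\|f\|_{p'}$ for small $\varepsilon$. A point has zero capacity, so $u$ transfers to an $H^1$ solution on $M$ with the same quotient. Thus $J(M,g)>J_n$. ∎
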